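\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ad}{\mathbb{A}_F}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\ov}{\mathfrak{o}_v}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
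\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\title[Manin's conjecture for affine groups over function fields]{Manin's conjecture for bi-equivariant compactifications of affine groups over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for every smooth bi-equivariant compactification of every smooth connected affine group over a global function field. There is no restriction on the characteristic, the constant field or the boundary. The group may be pseudo-reductive or have a wound unipotent radical. The proof rests on a structure theorem for groups that have a smooth equivariant compactification, which also classifies such compactifications for wound unipotent groups.
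\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT,BM} describes the growth of the number of rational points of bounded anticanonical height on a variety whose anticanonical class is sufficiently positive. Peyre predicted the leading constant and the adelic distribution of the points; see \cite{Pey} for global function fields.

Compactifications of algebraic groups are a main testing ground. Over number fields the conjecture is known for toric varieties \cite{BT}, vector groups \cite{CLT}, bi-equivariant compactifications of unipotent groups \cite{ST}, and wonderful compactifications \cite{STT,GMO}. A recent preprint of Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} treats one-sided compactifications of semisimple groups and, under a normal crossings hypothesis, of solvable groups. Over global function fields, Bourqui \cite{Bou} proved the toric case. Alfaraj \cite{Alf} treated forms of $\Ga^n$, under hypotheses on the boundary divisor and on the characters occurring in the Poisson formula.

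Over a function field there are many more groups. The unipotent radical need not be defined over the ground field, it need not be split, and there may be no Levi subgroup. Sansuc's formula for the Tamagawa number, which underlies Peyre's constant, is false for general affine groups \cite{RosPath}. Boundary divisors can fail to be geometrically reduced. In this paper we treat all of these groups at once.

\begin{thm}\label{thm:short}
Let $G$ be a smooth connected affine group over a global function field, and let $X$ be a smooth projective bi-equivariant compactification of $G$. Then Manin's conjecture holds for the open subset $G\subset X$, with Peyre's constant, and the rational points of $G$ are equidistributed in the Brauer--Manin set of $X$.
\end{thm}

\subsection{Main theorem}
Let $F$ be the function field of a smooth projective geometrically connected curve $\cC$ of genus $g_F$ over $\mathbb{F}_q$, of characteristic $p$. For a place $v$ we use the usual notation $F_v$, $\ov$, $\pi_v$, $q_v$. We write $F_s\subset\bar F$ for separable and algebraic closures.

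Let $G$ be a smooth connected affine $F$-group of positive dimension. A \emph{smooth equivariant compactification} of $G$ is a smooth projective variety $X$ containing $G$ as a dense open subset, to which the action by left translations extends. It is \emph{bi-equivariant} if the action by right translations also extends.

Fix an adelic metric on $\omega_X^{-1}$ which is locally constant, takes values in $q^{\mathbb Z}$, and comes from a model at almost all places. Let $H$ be the associated height and $\tau_X$ Peyre's Tamagawa measure on $X(\ad)$. Put $\rho=\operatorname{rank}\Pic(X)$ and
\[
\alpha^*(X)=\int_{\Lambda_{\rm eff}(X)^\vee}e^{-\langle\omega_X^{-1},y\rangle}\,dy,
\qquad \beta(X)=\#\Ho^1(F,\Pic X_{F_s}).
\]
For an open and closed subset $U\subset X(\ad)$, define
\[
N_U(n)=\#\{x\in G(F)\cap U: H(x)=q^n\},\qquad
c_U=\alpha^*(X)\beta(X)\,\tau_X\bigl(U\cap X(\ad)^{\Br}\bigr).
\]
The precise form of Theorem \ref{thm:short} is the following.

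\begin{thm}\label{thm:main}
Let $X$ be a smooth bi-equivariant compactification of $G$. For every open and closed $U\subset X(\ad)$, the series $Z_U(s)=\sum_{x\in G(F)\cap U}H(x)^{-s}$ converges for $\re(s)>1$, and
\[
\lim_{s\to1^+}(s-1)^\rho Z_U(s)=c_U.
\]
Moreover, there is an integer $d\geq1$ such that, as $n\to\infty$,
\[
\frac1d\sum_{j=0}^{d-1}q^{-j}N_U(n+j)=(c_U+o(1))\,\frac{(\log q)^\rho}{(\rho-1)!}\,q^n n^{\rho-1}.
\]
\end{thm}

\begin{rem}\hfill
\begin{enumerate}[label=(\roman*)]
\item For forms of $\Ga^n$ this gives the anticanonical asymptotic of \cite{Alf} with none of its hypotheses. Our method does not give an error term or a meromorphic continuation, and we do not treat other line bundles.
\item The theorem implies that $G(F)$ is dense in $X(\ad)^{\Br}$.
\item One step uses the Margulis--Platonov conjecture (see Theorem \ref{thm:CSP}). For anisotropic groups of outer type $A$ its proof is in the recent preprint \cite{OAI}. We need that preprint only when $G$ has both such a simple factor and a non-trivial split unipotent normal subgroup.
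\end{enumerate}
\end{rem}

\subsection{The leading constant}
Let $T$ be the torus with character group $\Pic(X_{F_s})$. Let $\pi:Y\to X$ be the universal torsor having a rational point $e$ above the identity. Then $\Gt=\pi^{-1}(G)$ is a central extension of $G$ by $T$.

Let $D_\alpha$, $\alpha\in\cA$, be the irreducible components of $X\setminus G$. Choose a reduced irreducible component $E_\alpha$ of $(D_\alpha)_{\bar F}$ and let $F_\alpha$ be its field of definition. This is a finite extension of $F$, possibly inseparable. Put
\[
M=\prod_{\alpha\in\cA}\Res_{F_\alpha/F}\Gm .
\]
Equations for the divisors $\pi^{-1}(E_\alpha)$ define a homomorphism $f:\Gt\to M$. The next theorem shows that the existence of $X$ excludes the arithmetic pathologies of general affine groups.

\begin{thm}\label{thm:structure}
Let $X$ be a smooth equivariant compactification of $G$. Then $f$ is smooth and surjective, and its kernel $J$ is an extension
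\[
1\longrightarrow R\longrightarrow J\longrightarrow L\longrightarrow 1.
\]
Here $R$ is the maximal split unipotent normal subgroup of $\Gt$, and $L$ is a perfect pseudo-reductive group whose semisimple quotient over $\bar F$ is simply connected.
\end{thm}

For reductive groups this is Colliot-Th\'el\`ene's construction of flasque resolutions from universal torsors \cite{CT}. Theorem \ref{thm:structure} implies that $\Gt$ has Tamagawa number $1$. We prove that the rational points of $\Gt$ satisfy the Hardy--Littlewood formula on $Y$ (Theorem \ref{thm:HL}). Peyre's constant then follows by descent, as in Salberger's work \cite{Sal}.

\subsection{Purely inseparable examples}
A smooth connected unipotent group is \emph{wound} if it contains no copy of $\Ga$. The example studied in \cite{Alf} is the wound group $\Res_{F^{1/p}/F}\Gm/\Gm\subset\mathbb{P}^{p-1}$, and it is observed there that smooth compactifications of wound groups are hard to find. Up to the obvious operations there are no others.

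\begin{cor}\label{cor:wound}
Let $G$ be a wound unipotent group with a smooth equivariant compactification $X$. Let $F_\alpha^{\rm s}$ be the separable closure of $F$ in $F_\alpha$. Then
\[
G\cong\prod_{\alpha\in\cA}\bigl(\Res_{F_\alpha/F}\Gm\bigr)\big/\bigl(\Res_{F_\alpha^{\rm s}/F}\Gm\bigr),\qquad
X\cong\prod_{\alpha\in\cA}\Res_{F^{\rm s}_\alpha/F}\mathbb{P}^{[F_\alpha:F^{\rm s}_\alpha]-1}.
\]
\end{cor}

\begin{exmp}
For a finite-dimensional associative $F$-algebra $A$, the space $\mathbb{P}(A)$ is a bi-equivariant compactification of $A^\times/\Gm$. Take for $A$ an algebra of block triangular matrices over $F^{1/p}$. Then the geometric unipotent radical is not defined over $F$, and $R$ and $L$ are in general both non-trivial. Theorem \ref{thm:main} applies to all varieties obtained from products of such spaces by repeatedly blowing up smooth invariant subvarieties.
\end{exmp}

\subsection{Outline of the paper}
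We prove Theorem \ref{thm:structure} in \S\ref{sec:structure} and collect its arithmetic consequences in \S\ref{sec:arith}. Local densities are computed in \S\ref{sec:measures}.

In \S\ref{sec:char} we show that every non-trivial automorphic character of $\Gt$ oscillates near the boundary. In characteristic $p$ such a character need not factor through a commutative algebraic quotient, so we cannot write it down. Instead we extend its reciprocity law to constant field extensions of large prime degree. Over those fields we deform rational points until they meet the boundary in general position.

In \S\ref{sec:equi} we pass from characters to all automorphic functions by an ergodic argument. Counting by equidistribution follows \cite{GMO}, and averages over transverse contacts with the boundary are also used over number fields in \cite{TTT}. Theorem \ref{thm:main} is proved in \S\ref{sec:proofs}, and Corollary \ref{cor:wound} in \S\ref{sec:wound}.

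\section{The Picard group and the universal torsor}\label{sec:structure}

In this section $X$ is a smooth equivariant compactification of $G$.

\subsection{The group $\Gt$}
The variety $X_{\bar F}$ is rational, so $\Ho^1(X,\mathcal O_X)=0$. Hence the Picard scheme of $X$ is \'etale, $\Pic(X_{F_s})=\Pic(X_{\bar F})$ is free of finite rank, and $\Br(X_{F_s})=0$; see \cite[Corollary 5.1.3, Theorem 5.2.5]{CTSk} and \cite[\S3]{Alf}. It follows that $Y$ remains a universal torsor over every algebraic extension $k$ of $F$. Therefore \cite[\S2.1]{CTS}
\begin{equation}\label{eq:Y}
k[Y]^\times=k^\times,\qquad \Pic(Y_k)=0 .
\end{equation}

The connected group $G$ acts trivially on the Picard scheme. So the $T$-equivariant automorphisms of $Y$ that cover a left translation form a central extension $\Gt$ of $G$ by $T$. We identify $\Gt$ with its orbit $\pi^{-1}(G)$ through $e$. If $X$ is bi-equivariant, right translations lift in the same way. Commutators of left and right lifts give a bimultiplicative morphism $G\times G\to T$, which is trivial because characters do not deform. In that case both translation actions of $\Gt$ extend to $Y$.

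By \eqref{eq:Y} there is a unique $f_\alpha\in F_\alpha[Y]$ with divisor $\pi^{-1}(E_\alpha)$ and $f_\alpha(e)=1$. By Rosenlicht's lemma it is a character of $\Gt_{F_\alpha}$. These characters define $f:\Gt\to M$.

We will often use that $F$ and $F_s$ have degree of imperfection one.

\begin{lem}\label{lem:derivative}
Let $k$ be $F$ or $F_s$. Let $E\subset X_{\bar F}$ be a prime divisor whose field of definition $k'$ over $k$ is inseparable over $k$. Let $h\in k'[Y]$ have divisor $\pi^{-1}(E)$, and let $\partial$ be a non-zero derivation of $k'$. Then $\partial$ kills $k$, and so acts on $k'[Y]=k'\otimes_k k[Y]$. The function $\partial h$ does not vanish identically on $\pi^{-1}(E)$.
\end{lem}
\begin{proof}
The derivations of $k'$ form a line, and some non-zero derivation kills $k$. Thus $k\subset\ker\partial=k'^p$. If $h$ divides $\partial h$, the ideal generated by $h$ is stable under all derivations of $k'/k'^p$. By Jacobson's descent it is then defined over $k'^p$, contrary to the minimality of $k'$.
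\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}
We use two theorems of Rosengarten, valid over any field of degree of imperfection one.
\begin{enumerate}[label=(R\arabic*)]
\item A unirational solvable group containing no copy of $\Ga$ is commutative \cite[Theorem 1.5]{RosRig}.
\item Every commutative $p$-torsion wound group is the quotient of a commutative pseudo-reductive group by its maximal torus \cite{RosPerm}.
\end{enumerate}

\begin{lem}\label{lem:picwound}
A commutative wound group $N$ over $F_s$ with $\Pic(N)=0$ is trivial.
\end{lem}
\begin{proof}
Suppose $N\ne1$. Each $p^jN/p^{j+1}N$ is a quotient of $N/pN$, so $N/pN$ is not split. Hence $N$ has a non-trivial $p$-torsion wound quotient $N'$. By (R2) we have $\Ext^1(N',\Gm)\ne0$. The kernel of $N\to N'$ has no characters, so $\Ext^1(N',\Gm)$ injects into $\Ext^1(N,\Gm)\subset\Pic(N)$. This is a contradiction.
\end{proof}

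The formation of $R$ commutes with separable extensions, so we may prove the theorem over $k=F_s$. Put $Q=\Gt/R$, let $W$ be its $k$-unipotent radical, and let $C$ be a Cartan subgroup of $Q$.

\medskip\noindent\emph{Step 1: $C$ is commutative and contains no $\Ga$.}
The group $W$ is wound, so tori act trivially on it and $W\subset C$ \cite[B.4.4]{CGP}. The quotient $C/W$ is a Cartan subgroup of a pseudo-reductive group, hence is commutative and pseudo-reductive \cite[1.2.4]{CGP}. So $C$ contains no $\Ga$.

Very free rational curves on $X$ are parametrized by a smooth $k$-scheme, in which $k$-points are dense. Translating such curves, we see that the rational $k$-curves through $1\in G$ have dense union. A finite product of them dominates $G$. Thus $G$, $\Gt$ and $Q$ are unirational.

By \cite[2.1.8, 2.1.10]{CGP}, $Q$ has an open cell $U^-\times C\times U^+$, where $U^\pm$ are split unipotent subgroups of the derived group $\mathcal DQ$. Its preimage $Y^\circ\subset\Gt$ is a product of $C$ and an affine space. Let $c:Y^\circ\to C$ be the projection. It follows that $C$ is unirational, hence commutative by (R1). It also follows from \eqref{eq:Y} that $\Pic(C)=0$.

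\medskip\noindent\emph{Step 2: local symbols.}
The complement of $Y^\circ_{\bar F}$ is a union of prime divisors $\pi^{-1}(E_1),\dots,\pi^{-1}(E_n)$. We number them so that $E_1,\dots,E_r$ are the boundary components of $X_{\bar F}$. Let $k_i$ be the field of definition of $E_i$ over $k$, and let $f_i\in k_i[Y]$ be the equation of $\pi^{-1}(E_i)$ with $f_i(e)=1$. Each $f_i$ is the pullback under $c$ of a character of $C_{k_i}$. By \eqref{eq:Y} these characters form a basis of the character group of $C_{\bar F}$. They define a homomorphism
\[
f':C\longrightarrow\prod_{i=1}^nM_i,\qquad M_i=\Res_{k_i/k}\Gm,
\]
and $M=\prod_{i\le r}M_i$. We construct a section of $f'$.

Fix $i$. We first find a smooth $k$-curve $Z\to Y$ and a closed point $z\in Z$ with residue field $k_i$, such that at the point $\bar z\in Z_{\bar F}$ above $z$ the function $f_i$ has a simple zero and the other $f_j$ do not vanish. If $k_i=k$, take a curve transverse to $\pi^{-1}(E_i)$ at a general $k$-point. Otherwise write $k_i=k(a)$, and let $\partial$ be the derivation with $\partial a=1$. By Lemma \ref{lem:derivative}, a general $k_i$-point $y$ of $\pi^{-1}(E_i)$ has $(\partial f_i)(y)\neq0$. Choose \'etale coordinates over $k$ near $y$, and write the coordinates of $y$ as $P(a)$ for a polynomial map $P:\mathbb A^1_k\to\mathbb A_k^{\dim Y}$. Let $Z$ be the component of the fibre product through $z=(y,a)$, and let $u$ be the coordinate on $\mathbb A^1$. Applying $\partial$ to $f_i(y)=0$ gives $(df_i/du)(\bar z)=-(\partial f_i)(y)\ne0$, as required.

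Let $B=\mathcal O_{Z,z}/\mathfrak m_z^l$ with $l$ large. The local symbol of $c:Z\dashrightarrow C$ at $\bar z$ \cite[Chapters III, V]{Ser} defines a homomorphism $(\Res_{B/k}\Gm)_{\bar F}\to C_{\bar F}$. It is defined over $k$. Indeed, any $b\in B^\times$ lifts to a function $h\in k(Z)$ that is close to $1$ at all other places where $c$ is undefined. By reciprocity the symbol of $b$ is $c(\Div h)^{-1}$, which lies in $C(k)$, and the points $b$ are Zariski dense.

The kernel of $\Res_{B/k}\Gm\to M_i$ is split unipotent, so it maps trivially to $C$. The inverse of the symbol therefore gives a homomorphism $s_i:M_i\to C$. The local symbol of $f_j$ is the tame symbol. Hence for a scalar $b$ we have $f_i(s_i(b))=b$, and $f_j(s_i(b))=1$ for $j\neq i$. A geometric character of $M_i$ is determined by its restriction to the scalars, so $\prod s_i$ is a section of $f'$.

\medskip\noindent\emph{Step 3: conclusion.}
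We have $C=N\times\prod M_i$, where $N$ is smooth and connected with no geometric characters. So $N$ is wound, and $\Pic(N)=0$. By Lemma \ref{lem:picwound}, $N=1$. The group $\prod M_i$ has no non-trivial smooth connected unipotent subgroup, so $W=1$. Thus $Q$ is pseudo-reductive, and $L=\mathcal DQ$ is perfect and pseudo-reductive \cite[1.2.6]{CGP}.

For $i>r$ the point $z$ maps into $\Gt$. The composite of $c$ with $C\to Q/L$ is the natural map $\Gt\to Q/L$, which is regular at $z$. Its local symbol is therefore trivial on units, and $s_i(M_i)\subset L$. Since $C\to Q/L$ is surjective, so is $\prod_{i\le r}s_i:M\to Q/L$. This map is also a section of $f:Q/L\to M$. Hence $Q/L\cong M$.

Finally $\Pic(\Gt_{\bar F})=0$ by \eqref{eq:Y}, so the reductive quotient of $\Gt_{\bar F}$ has simply connected derived group. That derived group is the semisimple quotient of $L_{\bar F}$. \qed

\section{The Hasse principle, approximation, and a spectral gap}\label{sec:arith}

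From now until \S\ref{sec:wound}, $X$ is bi-equivariant. We keep the notation $Q=\Gt/R$.

\subsection{The arithmetic of $\Gt$}
By \cite[10.1.4, 10.2.1]{CGP}, $L$ is the product of a totally non-reduced group and a central quotient of a Weil restriction of simply connected or basic exotic groups. The central kernel is trivial. Indeed, this Weil restriction embeds in a Weil restriction of its geometric simple factors. The kernel maps trivially to those factors by Theorem \ref{thm:structure}, so it vanishes by adjunction.

Now \cite[Theorem 2.3.8]{Con} gives the following. We have $L=\prod L_i$ with each $L_i$ normal in $Q$. For each $i$ there are a finite extension $F_i/F$, an absolutely simple simply connected $F_i$-group $L_i'$, and a homomorphism $L_i\to\Res_{F_i/F}L_i'$. It is bijective on global and local $\Ho^1$, and a topological isomorphism on global, local and adelic points. The same holds over finite separable extensions of $F$. We identify these groups of points.

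By theorems of Harder and Bruhat--Tits, $L_i'$ has trivial $\Ho^1$ over $F_i$ and its completions. By the theorem of Prasad and Margulis, it satisfies strong approximation away from any place where it is isotropic. Split unipotent groups have trivial $\Ho^1$, compact adelic quotient, and strong approximation away from any place. We conclude:
\begin{itemize}
\item $\Ho^1(F,\Gt)=1$, and $\Gt$ satisfies weak approximation;
\item $\Gt\to Q$ and $Q\to M$ are surjective on global, local and adelic points;
\item $J$ satisfies strong approximation away from any infinite set of places.
\end{itemize}

Let $q_\alpha$ be the size of the constant field of $F_\alpha$. Define a surjective homomorphism
\[
\deg:\Gt(\ad)\to\mathbb Z^{\cA},\qquad |f_\alpha(g)|=q_\alpha^{-\deg_\alpha g}.
\]
Let $\Gt^1$ be its kernel, and $Q^1$ the image of $\Gt^1$ in $Q(\ad)$. The norms of the $f_\alpha$ generate the $F$-characters of $\Gt$, so $\Gt^1$ is unimodular.

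Put $\zeta^*=\prod_\alpha\Res_{s=1}\zeta_{F_\alpha}(s)$ and $\lambda_v=\prod_{w\mid v}(1-q_w^{-1})$, where $w$ runs over the places of all the $F_\alpha$. For a left invariant top form $\omega_{\Gt}$, the Tamagawa measure is
\[
dg=q^{(1-g_F)\dim Y}(\zeta^*)^{-1}\prod_v\lambda_v^{-1}|\omega_{\Gt}|_v .
\]
For a pseudo-reductive group, $\tau(Q)=\#\Ext^1(Q,\Gm)/\#\Sh(Q)$ by \cite[Theorem 1.1]{RosTam}. Here $\Pic(Q)=0$ and $\Ho^1(F,Q)=1$, so $\tau(\Gt)=\tau(R)\tau(Q)=1$. With the normalization of \cite[Chapter I]{Oes}, this says
\begin{equation}\label{eq:covol}
\vol(\Gt(F)\backslash\Gt^1)=\kappa,\qquad\text{where }\ \kappa:=\prod_{\alpha\in\cA}\log q_\alpha .
\end{equation}

\subsection{Two facts on simple groups}

\begin{thm}[Prasad--Rapinchuk {\cite[Theorem B]{PR}}]\label{thm:CSP}
Let $L'$ be an absolutely simple simply connected group over a global function field $F'$. Let $\Sigma$ be a set of places at which $L'$ is isotropic, containing almost all places that split completely in some finite Galois extension of $F'$. Let $K'$ be a compact open subgroup of the group of adelic points of $L'$ away from $\Sigma$. Then every finite index subgroup of $L'(F')\cap K'$ contains $L'(F')\cap K''$ for some open subgroup $K''\subset K'$.
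\end{thm}

In \cite{PR} this is proved assuming the Margulis--Platonov conjecture for $L'(F')$. That conjecture was known except for anisotropic groups of outer type $A$, and it is proved in general in \cite{OAI}.

\begin{lem}\label{lem:gap}
There is $\epsilon_0>0$ with the following property. Let $u$ be a place of $F_i$, outside a fixed finite set, at which $L'_i$ splits. Let $\phi\in L^2(Q(F)\backslash Q^1)$ be fixed by $L_i'(\mathfrak o_u)$ and orthogonal to all $L_i(\ad)$-invariant functions. Then $\|h\phi-\phi\|\geq\epsilon_0\|\phi\|$ for all $h\in L_i'(F_{i,u})\setminus L_i'(\mathfrak o_u)$.
\end{lem}
\begin{proof}
Let $\cH_0$ be the orthogonal complement of the $L_i(\ad)$-invariant functions. By strong approximation it has no non-zero $L'_i(F_{i,u})$-invariant vector. By the Cartan decomposition we may take $h=\nu(\pi_u)$ for a non-zero dominant cocharacter $\nu$.

Suppose that $L'_i$ has absolute rank at least two. The Steinberg group of the same type over $\mathbb F_p[x,y,z]$ has property (T) \cite[Theorem 1.1]{EJK}. Send $x,y,z$ to a generator of the residue field, $\pi_u$ and $\pi_u^{-1}$. This gives a homomorphism to $L'_i(F_{i,u})$ with dense image. A fixed finite generating set of root elements maps into the groups $U_a(\pi_u^{-l}\mathfrak o_u)$, with $l$ independent of $u$. The highest long root and the highest short root are both positive on $\nu$. So each $U_a(\pi_u^{-l}\mathfrak o_u)$ is conjugate under $L'_i(\mathfrak o_u)$ to a subgroup of $h^{-l}L'_i(\mathfrak o_u)h^l$. Its elements move $\phi$ by at most $2l\|h\phi-\phi\|$, and property (T) gives the bound.

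If the rank is one, $L'_i$ is the norm one group of a quaternion algebra. As a representation of $L_i(\ad)$, the space $\cH_0$ is a direct integral of conjugates of $L^2_0(L_i(F)\backslash L_i(\ad))$. By Drinfeld's theorem \cite{Dri} and the Jacquet--Langlands correspondence, it is tempered at $u$. Hence $|\langle h\phi,\phi\rangle|\le\Xi(h)\|\phi\|^2\le\frac56\|\phi\|^2$, where $\Xi$ is the Harish-Chandra function \cite{CHH}.
\end{proof}

\section{Measures and local densities}\label{sec:measures}

By \eqref{eq:Y}, $Y$ has a nowhere vanishing top form $\omega_Y$. We scale it so that $\omega_Y=\theta\,\omega_{\Gt}$ on $\Gt$, for an $F$-character $\theta$.

Fix a \emph{box}, that is, a non-empty compact open subset $\Omega=\prod_v\Omega_v$ of $Y(\ad)$. Choose a large finite non-empty set of places $S$. Over $\cC\setminus S$ all our varieties, groups and maps have good models, and $\Omega_v=\cY(\ov)$ for the model $\cY$ of $Y$. For $v\notin S$ put $K_v=\Gt(\ov)$. For $v\in S$ let $K_v\subset\Gt(F_v)$ be a compact open subgroup preserving $\Omega_v$ on both sides. Put $K=\prod K_v$.

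Let $\mu_v$ be the probability measure on $\Omega_v$ proportional to $|\omega_Y|_v$. The boundary has measure zero, so $\mu_v$ is a $K_v$-bi-invariant measure on $\Gt(F_v)$.

\subsection{Good places}
For $v\notin S$, let $\mathcal W_v$ be the set of places $w\mid v$ of the fields $F_\alpha$ with $q_w=q_v$. For $w\in\mathcal W_v$, let $\Omega_w$ be the set of $g\in\Omega_v$ such that $f(g)$ has valuation $1$ at $w$ and $0$ at all other places above $v$.

\begin{lem}\label{lem:local}
Let $v\notin S$ and $w\in\mathcal W_v$.
\begin{enumerate}
\item $\mu_v(\Omega_w)=q_v^{-1}+O(q_v^{-3/2})$, and the complement of $K_v\cup\bigcup_w\Omega_w$ has measure $O(q_v^{-2})$.
\item There is $l_0$, independent of $v$, such that if $g\in K_v\cup\Omega_w$ and $g'\in\Omega_v$ agree modulo $\pi_v^{l_0}$, then $g'\in gK_v$.
\item If $w$ is a place of $F_\alpha$, a fixed rational function on $Y$ with a pole along $\pi^{-1}(D_\alpha)$ is non-integral on all but a proportion $O(q_v^{-1})$ of $\Omega_w$.
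\end{enumerate}
\end{lem}
\begin{proof}
The points whose reduction lies in a fixed closed subset of codimension two have measure $O(q_v^{-2})$. So consider $g\notin K_v$ whose reduction lies on exactly one geometric boundary component. This component is defined over the residue field, so it corresponds to a place $w\in\mathcal W_v$ of some $F_\alpha$. By Lang--Weil, the set of such $g$ for a given $w$ has measure $q_v^{-1}+O(q_v^{-3/2})$.

If $F_\alpha/F$ is separable, we may assume that $f_\alpha$ is smooth at the reduction of $g$. Then $w(f_\alpha(g))\ge2$ for a proportion $q_v^{-1}$ of its residue class. If $F_\alpha/F$ is inseparable, take $\partial$ as in Lemma \ref{lem:derivative}. We may assume that $(\partial f_\alpha)(g)$ is a unit at $w$. It equals $\partial(f_\alpha(g))$, since $\partial$ kills $F_v$. For almost all $w$ the derivation $\partial$ preserves $\mathfrak o_w$, and therefore $w(f_\alpha(g))=1$. This proves (1).

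For (2), let $\Delta$ be the product of the norms of the $f_\alpha$. Each coordinate of $g^{-1}g'$ differs from that of $e$ by $h(g,g')/(\Delta(g)\Delta(g'))^l$, where $h$ is regular on $\cY\times\cY$ and vanishes on the diagonal. As $v(\Delta(g))\le1$, the claim follows.

For (3), the reciprocal of the function is regular and zero on a dense open subset of $\pi^{-1}(D_\alpha)$. The complement of this subset has codimension two in $Y$.
\end{proof}

\subsection{Euler products}
We write $\bd\to\infty$ when every coordinate of $\bd\in\mathbb Z^\cA$ tends to $+\infty$. Characters of adelic groups are continuous and unitary. Let $S'\supset S$ be finite, and let $\chi=\prod\chi_v$ be a character of $\Gt(\ad)$ that is trivial on $K_v$ for $v\notin S'$. Define coefficients $c_{S'}(\chi,\bd)$ by
\begin{equation}\label{eq:euler}
\sum_{\bd}c_{S'}(\chi,\bd)z^{\bd}=\prod_{v\notin S'}\frac1{\mu_v(K_v)}\int\chi_v(g)\,z^{\deg g}\,d\mu_v(g),
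\qquad z=(z_\alpha)_{\alpha\in\cA}.
\end{equation}

\begin{lem}\label{lem:euler}\hfill
\begin{enumerate}
\item The numbers $c_{S'}(1,\bd)$ are bounded. As $\bd\to\infty$ they tend to
\[
c_{S'}=\kappa\,\zeta^*\prod_{v\in S'}\lambda_v\prod_{v\notin S'}\frac{\lambda_v}{\mu_v(K_v)}>0 .
\]
\item If $c_{S'}(\chi,\bd)$ does not tend to $0$, there is $z$ with all $|z_\alpha|=1$ such that $\sum_v\int|\chi_v(g)z^{\deg g}-1|^2d\mu_v<\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
We work in the Banach algebra of power series with absolutely summable coefficients. Let $\chi(w)$ be the mean of $\chi_v$ on $\Omega_w$. By Lemma \ref{lem:local}, the factor at $v$ in \eqref{eq:euler} is
\[
1+\sum_{w\in\mathcal W_v}q_v^{-1}\chi(w)z_{\alpha(w)}^{\deg w}+O(q_v^{-3/2}),
\]
where $w$ is a place of $F_{\alpha(w)}$ and its degree is taken over the constant field of $F_{\alpha(w)}$.

For $\chi=1$ put $z_\alpha=q_\alpha^{-s_\alpha}$. Then \eqref{eq:euler} is $\prod_\alpha\zeta_{F_\alpha}(1+s_\alpha)$ times an element of the Banach algebra with value $c_{S'}/(\kappa\zeta^*)$ at $z=1$. The coefficients of the product of zeta functions are bounded and tend to $\kappa\zeta^*$. This gives (1).

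In general, let $a_\alpha(n)$ be the average of $\chi(w)$ over the places $w$ of $F_\alpha$ of degree $n$ that occur, and $0$ if there are none. By the prime number theorem, \eqref{eq:euler} is an element of the Banach algebra times
\[
\prod_{\alpha\in\cA}\exp\Bigl(\sum_{n\geq1}a_\alpha(n)z_\alpha^n/n\Bigr).
\]
Since $|a_\alpha(n)|\le1$, each factor has coefficients bounded by $1$. By Hal\'asz's theorem \cite[Theorem 1.1]{GHS}, these coefficients tend to $0$ unless $\sum_n(1-\re(a_\alpha(n)z_\alpha^n))/n<\infty$ for some $|z_\alpha|=1$. Under the hypothesis of (2) the latter must hold for every $\alpha$. With Lemma \ref{lem:local}(1) this gives (2).
\end{proof}

Put $\tau_Y=q^{(1-g_F)\dim Y}\prod_v|\omega_Y|_v$. The product converges on $\Omega$, by Lemma \ref{lem:local}(1) and the convergence of the product defining $dg$. Let $\Omega^\bd$ be the compact open set of $g\in\Omega\cap\Gt(\ad)$ with $\deg g=\bd$. On $\Omega\cap\Gt(\ad)$ we have
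\[
|\theta(g)|\,dg=\frac{\kappa\,\tau_Y(\Omega)}{c_S}\prod_{v\in S}\mu_v\prod_{v\notin S}\frac{\mu_v}{\mu_v(K_v)} .
\]
The function $|\theta|$ is constant on $\Omega^\bd$. Let $\mu_\bd$ be the probability measure on $\Omega^\bd$ proportional to $dg$. Under $\mu_\bd$, the law of $g_{S'}=(g_v)_{v\in S'}$ has density proportional to $c_{S'}(1,\bd-\deg g_{S'})$ with respect to $\prod_{v\in S'}\mu_v$. Lemma \ref{lem:euler}(1) and dominated convergence now give the following.

\begin{cor}\label{cor:volume}
The integrals $\int_{\Omega^\bd}|\theta|\,dg$ are bounded and tend to $\kappa\,\tau_Y(\Omega)$ as $\bd\to\infty$. For each finite $S'$, the law of $g_{S'}$ under $\mu_\bd$ tends to $\prod_{v\in S'}\mu_v$ in total variation.
\end{cor}

\section{The non-trivial characters}\label{sec:char}

\begin{thm}\label{thm:char}
Let $\chi$ be a character of $\Gt(\ad)$ which is trivial on $\Gt(F)$ and satisfies $\sum_v\int|\chi_v-1|^2d\mu_v<\infty$. Then $\chi=1$.
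\end{thm}

\subsection{Reductions}
Suppose first that $\chi$ is trivial on $R(\ad)$. The groups $L_i'(F_{i,u})$ are perfect at split places, so by strong approximation $\chi$ is trivial on $J(\ad)$. It is then given by idele class characters of the $F_\alpha$ with $\sum_w|\chi(w)-1|^2/q_w<\infty$. These are trivial, because for a non-trivial idele class character $\sum_w\chi(w)q_w^{-s}$ stays bounded as $s\to1^+$.

In general, apply this to $\chi^{p^l}$, where $p^l$ is the exponent of $R$. We find that $\chi$ has $p$-power order. It remains to show that $\chi$ is trivial on $R(\ad)$.

We enlarge $S$ and shrink $K$ so that $\chi(K)=1$. By smoothening and dilatation at the places of $S$, we may assume that $K_v=\cG(\ov)$ for all $v$, where $\cG$ is a smooth affine model of $\Gt$ over $\cC$. We may also assume that for $v\in S$ the points of $\cG$ in any finite unramified extension of $\ov$ form a pro-$p$ group.

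For $v\notin S$ let
\[
\mathcal B_v=\Omega_v\setminus\Bigl\{g\in K_v\cup\bigcup_{w\in\mathcal W_v}\Omega_w:\ \chi_v(g)=1\Bigr\},
\qquad b_n=\sum_{v\notin S,\ \deg v=n}\mu_v(\mathcal B_v).
\]
As $\chi$ has finite order, the hypothesis and Lemma \ref{lem:local} give $\sum b_n<\infty$. The sum of the reciprocals of the primes diverges. So a diagonal argument gives an infinite set of primes $\mathcal M$ with
\begin{equation}\label{eq:goodm}
m\,b_{jm}\to0\quad\text{as $m\to\infty$ in $\mathcal M$, for each fixed $j\geq1$.}
\end{equation}

\subsection{Reciprocity over constant extensions}
Let $m\neq p$ be a prime, let $F^{(m)}=F\otimes_{\mathbb F_q}\mathbb F_{q^m}$, and let $\sigma$ generate its Galois group over $F$. A place $v$ splits completely if $m\mid\deg v$, and is inert otherwise. For a place $u$ of $F^{(m)}$ put $K_u=\cG(\mathfrak o_u)$. If $u$ lies above a split place $v$ then $F^{(m)}_u=F_v$, and we write $\chi_u$ for $\chi_v$. Define
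\[
\varepsilon_m(\gamma)=\prod_{u\text{ split}}\chi_u(\gamma),\qquad
\Gamma_m=\{\gamma\in\Gt(F^{(m)}):\gamma\in K_u\text{ for all inert }u\}.
\]
Thus $\varepsilon_m$ is a $\sigma$-invariant character of $\Gt(F^{(m)})$ of $p$-power order.

\begin{prop}\label{prop:reciprocity}
For all large primes $m$, the character $\varepsilon_m$ is trivial on $\Gamma_m$.
\end{prop}
\begin{proof}
Take $m$ so large that all places of $S$ are inert and $m>[F_i:F]$ for all $i$. For $\gamma\in\Gamma_m^\sigma\subset\Gt(F)$ we have $\varepsilon_m(\gamma)=\chi(\gamma)^m=1$.

We use a standard fact on coprime actions. If $\sigma$ acts on a pro-$p$ group or a locally finite $p$-group $\Pi$, then $\Pi^\sigma$ surjects onto the fixed points of every $\sigma$-equivariant quotient. In particular, a $\sigma$-invariant character of $\Pi$ which is trivial on $\Pi^\sigma$ is trivial.

The group $\Gamma_m\cap R$ is nilpotent of $p$-power exponent, hence locally finite. So $\varepsilon_m$ is trivial on it.

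Next put $K^J=\prod_{u\text{ inert}}(K_u\cap J)$. On $\Gamma_m\cap J$ the character $\varepsilon_m$ factors through the image in $L(F^{(m)})$. By strong approximation for $R$, this image is the intersection of $L(F^{(m)})$ with the compact open image of $K^J$. A place of $F_i\otimes\mathbb F_{q^m}$ that splits in the constant extension of degree $m$ lies above a split place of $F$. So Theorem \ref{thm:CSP} applies to each factor, with $\Sigma$ the set of places above split places. It shows that $\varepsilon_m$ is continuous on $\Gamma_m\cap J$ for the topology of $K^J$.

By strong approximation for $J$ over $F^{(m)}$ and over $F$, the character extends to a $\sigma$-invariant character of $K^J$ which is trivial on $(K^J)^\sigma$. By the coprime action fact, it is trivial on the maximal normal pro-$p$ subgroup of each $K_u\cap J$. The quotient by that subgroup is trivial for $u$ above $S$. For the other $u$ it is the group of points of a connected reductive group over a finite field with more than three elements. Such a group has no non-trivial character of $p$-power order. Hence $\varepsilon_m$ is trivial on $\Gamma_m\cap J$.

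Finally let $\gamma\in\Gamma_m$, and put $\gamma^*=\gamma\,\sigma(\gamma)\cdots\sigma^{m-1}(\gamma)$. Then $f(\gamma^*)\in M(F)$. At each inert place $u\mid v$ it lies in $f(K_u)^\sigma=f(K_v)$; this equality follows from Lang's theorem for $v\notin S$, and from the coprime action fact for $v\in S$. Lift $f(\gamma^*)$ to $\Gt(F)$ and apply strong approximation for $J$. We obtain $\gamma_1\in\Gamma_m^\sigma$ with $f(\gamma_1)=f(\gamma^*)$. Then $\varepsilon_m(\gamma)^m=\varepsilon_m(\gamma^*\gamma_1^{-1})=1$, and so $\varepsilon_m(\gamma)=1$.
\end{proof}

\subsection{Deforming a rational point}

\begin{lem}\label{lem:forms}
A non-zero left invariant $1$-form on $\Gt$ has a pole along some $\pi^{-1}(D_\alpha)$.
\end{lem}
\begin{proof}
Work over $\bar F$, and suppose that the form $\eta$ is regular on $Y$. Choose divisors $B_i$ whose classes form a basis of $\Pic(X)$. They determine a rational section of $\pi$; let $\eta'$ be the pullback of $\eta$ under it. As $\eta$ is $T$-invariant, its values on the vector fields coming from $T$ are regular functions on $X$, hence constant. So there are $a_i\in\bar F$ such that, locally on $X$, the form $\eta'$ is the sum of a regular form and $\sum a_i\,d\log h_i$, where $h_i$ is a local equation of $B_i$.

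A birational map $\mathbb P^n\dashrightarrow X$ is defined in codimension one. Hence on $\mathbb P^n$ the form $\eta'$ has logarithmic poles with constant residues. By the residue theorem on a general line, its residue divisor has degree $0$ in $\bar F$. So that divisor is $\sum c_j\Div(\varphi_j)$ for some $c_j\in\bar F$ and rational functions $\varphi_j$. Since $\mathbb P^n$ has no regular $1$-forms, $\eta'=\sum c_j\,d\log\varphi_j$. Taking residues on $X$ gives $\sum a_iB_i=\sum c_j\Div(\varphi_j)$, so all $a_i$ vanish. Thus $\eta$ descends to a regular form on $X$, and is zero.
\end{proof}

Let $\mathfrak g$ be the Lie algebra of $\cG$, a vector bundle on $\cC$, and let $\Xi$ be the finite set of non-zero elements of $\Ho^0(\cC,\mathfrak g^\vee\otimes\omega_\cC)$. For $v\notin S$ and $g\in\Omega_v\cap\Gt(F_v)$, the right action gives an inclusion of $\ov$-lattices $\mathfrak g_v\subset g^*T_{\cY/\cC}$. We say that $\xi\in\Xi$ \emph{has a pole at} $g$ if it is not integral on the larger lattice. By Lemmas \ref{lem:forms} and \ref{lem:local}(3), each $\xi$ has a pole on a non-empty open subset of $\Omega_v$, for infinitely many $v$.

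\begin{prop}\label{prop:deform}
Let $S_1\supset S$ and $V\neq\emptyset$ be disjoint finite sets of places. Let $\gamma_0\in\Gt(F)$ lie in $\Omega_v$ for $v\in V$, and in $K_v$ for $v\notin S_1\cup V$. Suppose that each $\xi\in\Xi$ has a pole at $\gamma_0$ at two or more places of $V$. Then for all large $m\in\mathcal M$ there is $\gamma\in\Gt(F^{(m)})$ with $\varepsilon_m(\gamma)=1$, such that $\gamma\in\gamma_0K_u$ for $u$ above $S_1$ and $\gamma\in K_u$ for all other inert $u$.
\end{prop}
\begin{proof}
Extend $\cY|_{\cC\setminus S_1}$ to a smooth separated $\cC$-scheme $\cY'$, using the model $\gamma_0\cG$ near $S_1$. The group $\cG$ acts on $\cY'$ on the right. The complement $\mathcal D$ of the open orbit lies over $\cC\setminus S_1$. For a section $\gamma$ of $\cY'$, the bundle $\cT_\gamma=\gamma^*T_{\cY'/\cC}$ contains $\mathfrak g$, and $\cT_\gamma/\mathfrak g$ is supported on the finite set $\gamma^{-1}(\mathcal D)$.

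For $v\in V$, let $\cT^{v}_{\gamma_0}\subset\cT_{\gamma_0}$ be the subsheaf that equals $\mathfrak g$ at $v$ and $\cT_{\gamma_0}$ elsewhere. By Serre duality and the hypothesis, $\Ho^1(\cT^v_{\gamma_0})=0$. Hence $\Ho^1(\cT_{\gamma_0})=0$, and $\gamma_0$ is a smooth $\mathbb F_q$-point of the algebraic space of sections of $\cY'$.

Let $\mathbf M$ be a smooth connected affine \'etale neighbourhood of $\gamma_0$ with an $\mathbb F_q$-point above $\gamma_0$. It is geometrically irreducible. By Hensel's lemma we can choose $\mathbf M$ so that the preimage of $\mathcal D$ in $\mathbf M\times\cC$ is a disjoint union of finite $\mathbf M$-schemes $Z_v$, $v\in V$, where the fibre of $Z_v$ at $\gamma_0$ is supported at $v$. The bundles $\cT^v_\gamma$ are then defined over all of $\mathbf M$. After shrinking $\mathbf M$ they all have vanishing $\Ho^1$. So $\Ho^0(\cT_\gamma)$ surjects onto the part of $\cT_\gamma/\mathfrak g$ supported on any one $Z_v$. Let $j_0$ bound the degrees of the fibres of the $Z_v$.

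Let $u$ be a place of $F^{(m)}$ not above $S_1$, of degree at most $j_0$ over $\mathbb F_{q^m}$. With $l_0$ as in Lemma \ref{lem:local}, consider the morphism of $\mathbb F_{q^m}$-varieties
\[
\mathbf M\times\Res_{l_0u/\mathbb F_{q^m}}\cG\longrightarrow\Res_{l_0u/\mathbb F_{q^m}}\cY,\qquad(\gamma,h)\longmapsto(\gamma|_{l_0u})\,h .
\]
For $\gamma\in\mathbf M(\mathbb F_{q^m})$ the closed point $u$ lies in at most one $Z_v$. By the surjectivity above, the morphism is therefore smooth at all $\mathbb F_{q^m}$-points. As $m$ and $u$ vary, these morphisms are fibres of a single family over $\coprod_{j\le j_0}\operatorname{Sym}^j(\cC\setminus S_1)$. So each of their fibres has $O(q^{m\dim\mathbf M})$ rational points, uniformly.

Now let $\mathcal B\subset\cY(\mathfrak o_u)$ be a right $K_u$-invariant union of classes modulo $\pi_u^{l_0}$. By the last bound and Lang--Weil for $\mathbf M$, the proportion of $\gamma\in\mathbf M(\mathbb F_{q^m})$ that lie in $\mathcal B$ is at most a constant times the normalized measure of $\mathcal B$.

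For inert $u$, take $\mathcal B=\cY(\mathfrak o_u)\setminus K_u$. There are boundedly many inert places of degree at most $j_0$, and together they exclude a proportion $O(q^{-m})$. For split $u\mid v$, take $\mathcal B=\mathcal B_v$, which is allowed by Lemma \ref{lem:local}(2). These places exclude a proportion $O(m\sum_{j\le j_0}b_{jm})$. By \eqref{eq:goodm}, for large $m\in\mathcal M$ some $\gamma$ avoids all these sets. At places of degree greater than $j_0$ not above $S_1$, it lies in $K_u$. So $\gamma$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm:char}}
Suppose that $\chi$ is non-trivial on $R(\ad)$. Fix places $v_1\in S$ and $v_0\notin S$. By strong approximation away from $v_1$, the character $\chi_{v_1}$ is non-trivial on $R(F_{v_1})$. By strong approximation away from $v_0$, there is $r\in R(F)$ with
\[
\chi_{v_1}(r)\neq1,\qquad r\in K_v\ \text{ for }v\neq v_0,v_1 .
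\]

The split unipotent group $R$, acting on the right, fixes a point of $X(F)$. It fixes the fibre of $\pi$ above this point, since there is no non-trivial homomorphism $R\to T$. By Lang's theorem that fibre meets $\Omega_{v_0}$. So the set of $g\in\Gt(F_{v_0})$ with $g\in\Omega_{v_0}$ and $gr\in\Omega_{v_0}$ is open and non-empty.

By weak approximation we can now choose $\gamma_0\in\Gt(F)$ and a finite set $V\ni v_0$ disjoint from $S$, such that both $\gamma_0$ and $\gamma_0r$ lie in $\Omega_v$ for all $v\in V$. Using four further places for each $\xi\in\Xi$, we also arrange that both satisfy the condition on poles in Proposition \ref{prop:deform}. Let $S_1$ consist of $S$ and the places $v\notin V$ where $\gamma_0\notin K_v$. Take a large $m\in\mathcal M$, so that all places of $S_1\cup V$ are inert. Let $\gamma$ and $\gamma'$ be the points given by Proposition \ref{prop:deform} for $\gamma_0$ and $\gamma_0r$.

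By strong approximation there is $\delta\in R(F)$ with $\gamma_0^{-1}\delta\gamma_0\in rK_v$ for $v\in S_1$, and $\delta\in K_v$ for all other inert $v$. Then $\gamma'^{-1}\delta\gamma\in\Gamma_m$. Proposition \ref{prop:reciprocity} gives $\varepsilon_m(\delta)=1$. On the other hand $\chi(\delta)=1$, so
\[
\varepsilon_m(\delta)=\prod_{v\text{ inert}}\chi_v(\delta)^{-m}=\prod_{v\in S_1}\chi_v(r)^{-m}=\chi_{v_1}(r)^{-m}\neq1 .
\]
This is a contradiction. \qed

\section{Equidistribution}\label{sec:equi}

Let $\cH=L^2(\Gt(F)\backslash\Gt^1)$, for the invariant probability measure. The group $\Gt^1$ acts on it unitarily by right translations.

\begin{thm}\label{thm:equi}
If $\phi\in\cH$ has mean zero, then
\[
\iint\langle g^{-1}g'\phi,\phi\rangle\,d\mu_\bd(g)\,d\mu_\bd(g')\longrightarrow0\qquad\text{as }\bd\to\infty .
\]
\end{thm}

\subsection{Averaging operators}
Let $I$ be a finite set of places outside $S$. Let $g_I$ have law $\prod_{v\in I}\mu_v$, and let $g_I'$ be a conditionally independent copy of $g_I$ given $\deg g_I$. Then $g_I^{-1}g'_I\in\Gt^1$. Define
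\[
P_I\phi=\EE\,(g_I^{-1}g_I'\,\phi).
\]
This is a positive self-adjoint contraction of $\cH$. For disjoint sets $I_1,\dots,I_j$ we claim that
\begin{equation}\label{eq:jensen}
\limsup_{\bd\to\infty}\iint\langle g^{-1}g'\phi,\phi\rangle\,d\mu_\bd\,d\mu_\bd\ \le\ \langle P_{I_1}\cdots P_{I_j}\phi,\phi\rangle .
\end{equation}
Indeed, for any $t$ of degree $\bd$ the double integral equals $\|\int t^{-1}g\phi\,d\mu_\bd\|^2$. Condition on the degrees $\deg g_{I_i}$ and on the components of $g$ outside $\bigcup I_i$. The blocks $g_{I_i}$ become independent, and the other components cancel in $g^{-1}g'$. Jensen's inequality and Corollary \ref{cor:volume} then give \eqref{eq:jensen}.

\begin{lem}\label{lem:blocks}
There is $c>0$ with the following property. Let $k$ exceed the degrees of the places in $S$. Let $\chi\neq1$ be a character of $\Gt^1$ which is trivial on $\Gt(F)$, and on $K_v$ for $\deg v\geq k$. Then $\langle P_I\chi,\chi\rangle\le1-c$ for $I=\{v:k\le\deg v\le b\}$ and all large $b$.
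\end{lem}
\begin{proof}
Any $x,y\in\Gt(F_v)$ can be brought into $\Gt^1$ by multiplying by elements supported on disjoint sets of other places. This does not change $[x,y]$. So $\chi$ kills all commutators of $\Gt(\ad)$, and extends to a character of $\Gt(\ad)$. Put $S'=\{v:\deg v<k\}$. By Theorem \ref{thm:char} and Lemma \ref{lem:euler}(2), $c_{S'}(\chi,\be)\to0$ as $\be\to\infty$.

We have $\langle P_I\chi,\chi\rangle=\sum_{\be}\Pr(\deg g_I=\be)\,|\EE(\chi(g_I)\mid\be)|^2$. Consider the $\be$ with $e_\alpha\geq\sqrt b$ and $q_\alpha^{e_\alpha}\le q^b$ for all $\alpha$. There are $\gg b^{|\cA|}$ of them. Places of degree greater than $b$ do not contribute to these coefficients of \eqref{eq:euler}. Hence $\EE(\chi(g_I)\mid\be)=c_{S'}(\chi,\be)/c_{S'}(1,\be)$, which tends to $0$ as $b\to\infty$. Also
\[
\Pr(\deg g_I=\be)=c_{S'}(1,\be)\prod_{v\in I}\mu_v(K_v)\sim c_S\prod_{v\notin S,\ \deg v\le b}\mu_v(K_v)\gg b^{-|\cA|},
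\]
by Lemma \ref{lem:local} and Mertens' estimate. The implied constants do not depend on $k$ or $\chi$.
\end{proof}

There are countably many such characters $\chi$. So we can choose disjoint blocks $I_1,I_2,\dots$, of degrees tending to infinity, such that:
\begin{enumerate}[label=(\alph*)]
\item $\limsup_k\langle P_{I_k}\chi,\chi\rangle\le1-c$ for each character $\chi\neq1$ of $\Gt^1$ trivial on $\Gt(F)$;
\item for each finite Galois extension of $F$, the sum of $q_v^{-1}$ over the $v\in I_k$ that split completely in it tends to infinity;
\item $P_{I_k}$ converges weakly to an operator $P$.
\end{enumerate}
The operator $P$ is a positive self-adjoint contraction. It commutes with $\Gt^1$. To see this, take $\phi,\phi'$ fixed by an open subgroup and $h\in\Gt^1$. Replacing almost all components of $h$ by $1$ changes neither $h\phi$ nor $h^{-1}\phi'$, and the resulting element commutes with $P_{I_k}$ for large $k$.

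\subsection{The fixed vectors of $P$}

\begin{prop}\label{prop:fixed}
The only vectors fixed by $P$ are the constants.
\end{prop}
\begin{proof}
Write $g_k,g_k'$ for $g_{I_k},g'_{I_k}$. The fixed space is
\[
\cH^P=\{\phi:\ \EE\|g_k^{-1}g_k'\phi-\phi\|^2\to0\}.
\]
It is closed and $\Gt^1$-invariant, contains the constants, and is stable under complex conjugation and $\phi\mapsto|\phi|$. So it consists of the functions measurable for an invariant $\sigma$-algebra. By Mackey's theorem \cite[Appendix B]{Zim}, $\cH^P=L^2(B\backslash\Gt^1)$ for a closed subgroup $B\supset\Gt(F)$. By (a), no non-trivial character of $\Gt^1$ is trivial on $B$. We must show that $B=\Gt^1$.

\medskip\noindent\emph{Step 1: an $R(\ad)$-invariant $\phi\in\cH^P$ is $L(\ad)$-invariant.}
The projection onto the $L_i(\ad)$-invariant vectors commutes with $Q^1$, hence with $P$. So we may assume that $\phi$ is orthogonal to those vectors and is fixed by an open subgroup. We show that $\phi=0$.

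Let $h$ be Haar distributed in $K_{I_k}=\prod_{v\in I_k}K_v$. The pairs $(g_k,hg_k')$ and $(g_k,g_k')$ have the same law. Therefore $\EE\|g_k^{-1}hg_k\phi-\phi\|^2\to0$. Comparing $\phi$ with its average over the compact group $g_k^{-1}K_{I_k}g_k$, we get
\begin{equation}\label{eq:sup}
\sup_{h\in K_{I_k}}\|g_k^{-1}hg_k\phi-\phi\|\to0\quad\text{in probability.}
\end{equation}

Fix a non-central $x\in L_i(F)$. The morphism $\Gt\to L_i$, $g\mapsto g^{-1}xg$, is $T$-invariant and non-constant. Since $X$ is proper and $L_i$ is affine, one of its coordinates has a pole along some $\pi^{-1}(D_\alpha)$. Apply Lemma \ref{lem:local} and (b). With probability tending to $1$, there is $v\in I_k$ such that $L_i'$ splits at all places above $v$ and $g_{k,v}^{-1}xg_{k,v}$ is non-integral. Choose a place $u\mid v$ of $F_i$ at which it is non-integral. The component $x_u\in L_i'(\mathfrak o_u)$ lifts to $K_v$. By Lemma \ref{lem:gap}, the supremum in \eqref{eq:sup} is then at least $\epsilon_0\|\phi\|$. Hence $\phi=0$.

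\medskip\noindent\emph{Step 2: $BR(\ad)=\Gt^1$.}
The subgroup $BR(\ad)$ is closed, because $R(F)\backslash R(\ad)$ is compact. By Step 1 it contains $J(\ad)$, so it is normal with abelian quotient. This quotient has no non-trivial character, so it is trivial.

\medskip\noindent\emph{Step 3: $B=\Gt^1$.}
Let $R=R_0\supset R_1\supset\cdots$ be the derived series. Its terms are split and normal in $\Gt$. Suppose that $BR_j(\ad)=\Gt^1$, and put $B'=BR_{j+1}(\ad)$, a closed subgroup. The group $B'\cap R_j(\ad)$ is normalized by $B'$ and by $R_j(\ad)$, hence by $\Gt^1$.

Let $\psi$ be a character of $R_j(\ad)$ that is trivial on $B'\cap R_j(\ad)$. For every $g\in\Gt^1$ the conjugate $\psi^g$ is trivial on $R_j(F)$. If $g_v=1$ for some $v$, then $\psi^g$ and $\psi$ agree on the dense subgroup $R_j(F)R_j(F_v)$, so they are equal. Such $g$ are dense in $\Gt^1$. Thus every such $\psi$ is invariant, and $[\Gt^1,R_j(\ad)]\subset B'$. It follows that $B'$ is normal with abelian quotient, so $B'=\Gt^1$. Induction on $j$ completes the proof.
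\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Apply \eqref{eq:jensen} to $j$ of the blocks $I_k$, and let their indices tend to infinity one after another. The upper limit is then at most $\langle P^j\phi,\phi\rangle$. As $j\to\infty$, the operator $P^j$ converges strongly to the projection onto $\cH^P$. Now use Proposition \ref{prop:fixed}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Counting on the universal torsor}
For a box $\Omega$ and $t\in T(\ad)$, put $N_\Omega(t)=\#\{\gamma\in\Gt(F):t\gamma\in\Omega\}$.

\begin{thm}\label{thm:HL}
The function $|\theta(t)|\,N_\Omega(t)$ is bounded, and it tends to $\tau_Y(\Omega)$ as $\deg t\to\infty$.
\end{thm}
\begin{proof}
Put $\bd=\deg t$. As $t$ is central, $t^{-1}\Omega^\bd$ is a $K$-bi-invariant compact open subset of $\Gt^1$. Let $\phi$ be the function $g\mapsto\sum_{\gamma\in\Gt(F)}1_K(\gamma g)$, scaled to have mean $1$. Unfolding and \eqref{eq:covol} give
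\[
N_\Omega(t)=\frac1\kappa\int_{\Omega^\bd}\langle t^{-1}g\phi,\phi\rangle\,dg
=\frac{\vol(\Omega^\bd)}{\kappa}\Bigl(1+\Bigl\langle\int t^{-1}g(\phi-1)\,d\mu_\bd,\ \phi\Bigr\rangle\Bigr).
\]
The inner product is bounded, and tends to $0$ by Theorem \ref{thm:equi}. Since $|\theta|=|\theta(t)|$ on $\Omega^\bd$, Corollary \ref{cor:volume} gives the result.
\end{proof}

\subsection{The effective cone}
We identify $\Pic(X_{\bar F})$ with the character group of $T$, so that the sections of a line bundle $\lambda$ are the functions on $Y$ of weight $\lambda$.

\begin{lem}\label{lem:cone}
The cone $\Lambda_{\rm eff}(X)$ is generated by the $D_\alpha$. The class $\omega_X^{-1}=\theta|_T$ lies in its interior.
\end{lem}
\begin{proof}
Work over $\bar F$. If $\lambda$ is effective, its sections form a non-zero finite-dimensional $\Gt\times\Gt$-submodule of $\bar F[\Gt]$. This submodule contains all matrix coefficients of some irreducible representation $\varrho$. Then $\det\varrho$ is a section of $(\dim\varrho)\lambda$ that does not vanish on $G$. Averaging over the Galois group gives the first claim.

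The function $\theta$ is the value of $\omega_Y$ on a wedge of left invariant vector fields. So it is an anticanonical section that does not vanish on $G$. These vector fields are tangent to every boundary component, so $\theta$ vanishes on each of them.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We first count the points of $\pi(\Gt(F))$. Contracting $\omega_Y$ with an invariant top polyvector of $T$ gives a nowhere vanishing section $\varpi$ of $\pi^*\omega_X$. It satisfies $\varpi(ty)=\theta(t)\varpi(y)$, and $H(\pi(y))=\prod_v\|\varpi(y)\|_v$ for $y\in Y(F)$.

Let $T^c$ be the maximal compact subgroup of $T(\ad)$. By Lang's theorem, $\pi(\cY(\ov))=X(F_v)$ for almost all $v$. The set $U\cap\pi(Y(\ad))$ is open and closed. It is a finite disjoint union of sets $\pi(\Omega)$, where $\Omega$ is a box that is a principal $T^c$-bundle over $\pi(\Omega)$, and on which $\prod_v\|\varpi\|_v$ has a constant value $h$. Fix one such box.

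Give $T(\ad)$ its Tamagawa measure $dt$. The convergence factors and the leading Artin $L$-values in $dt$ and in $\tau_X$ are mutually inverse. Hence
\begin{equation}\label{eq:fubini}
\tau_Y(\Omega)=h\vol(T^c)\,\tau_X(\pi(\Omega)).
\end{equation}
If $t\gamma\in\Omega$ then $H(\pi(\gamma))=h/|\theta(t)|$. So the number of points of height $q^n$ in $\pi(\Gt(F))\cap\pi(\Omega)$ is
\begin{equation}\label{eq:unfold}
\frac1{\vol(T^c)}\int_{t\in T(F)\backslash T(\ad),\ |\theta(t)|=hq^{-n}}N_\Omega(t)\,dt .
\end{equation}

Define $\ell:T(\ad)\to\Hom(\Pic X,\mathbb R)$ by $\ell(t)(\lambda)=-\log|\lambda(t)|$. Its image is a lattice $\Lambda$. By the definition of the Tamagawa number, each fibre of $\ell$ in $T(F)\backslash T(\ad)$ has volume $\tau(T)\operatorname{covol}(\Lambda)$. Let $\nu(n)$ be the number of $y\in\Lambda\cap\Lambda_{\rm eff}(X)^\vee$ with $\langle\omega_X^{-1},y\rangle=\log(q^n/h)$. By Lemma \ref{lem:cone}, $\nu(n)$ is a quasi-polynomial of degree $\rho-1$ for large $n$, and
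\begin{equation}\label{eq:alpha}
\operatorname{covol}(\Lambda)\sum_n\nu(n)q^{-(s-1)n}\sim\alpha^*(X)(s-1)^{-\rho}\qquad\text{as }s\to1^+ .
\end{equation}

The number $\deg_\alpha t$ is a positive multiple of $\ell(t)(D_\alpha)$, and it is bounded below when $N_\Omega(t)\ne0$. The lattice points in \eqref{eq:unfold} for which some $\deg_\alpha t$ is below a given bound therefore number $o(n^{\rho-1})$. By Theorem \ref{thm:HL} and \eqref{eq:fubini}, the quantity \eqref{eq:unfold} equals
\begin{equation}\label{eq:piece}
\tau(T)\,\tau_X(\pi(\Omega))\operatorname{covol}(\Lambda)\,\nu(n)\,q^n+o(q^nn^{\rho-1}).
\end{equation}

Since $\Ho^1(F,\Gt)=1$, we have $G(F)/\pi(\Gt(F))\cong\Ho^1(F,T)$. This group is finite, as all its classes are locally trivial outside a fixed finite set of places. To count the points of a coset $x\,\pi(\Gt(F))$, apply \eqref{eq:piece} to the pullbacks of $U$ and of the metric under translation by $x$. Summing over boxes and cosets, we get
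\begin{equation}\label{eq:periodic}
N_U(n)=(a_n+o(1))\,q^nn^{\rho-1}
\end{equation}
for a periodic sequence $a_n$. By \eqref{eq:alpha} we also get
\[
\lim_{s\to1^+}(s-1)^\rho Z_U(s)=\alpha^*(X)\,\tau(T)\sum_{x\in G(F)/\pi(\Gt(F))}\tau_X\bigl(U\cap x\,\pi(Y(\ad))\bigr).
\]

It remains to identify this constant. The set $x\,\pi(Y(\ad))$ consists of the adelic points at which the torsor $Y$ has everywhere locally the same class as at $x$. Since $\Br(X_{F_s})=0$, cup product with $Y$ identifies $\Ho^1(F,\Pic X_{F_s})$ with $\Br(X)/\Br(F)$ \cite{CTS}. By Tate--Nakayama duality, an adelic point lies in $X(\ad)^{\Br}$ if and only if its family of local classes comes from $\Ho^1(F,T)$. In that case the family comes from exactly $\#\Sh(T)$ classes. So the sum above is $\#\Sh(T)\,\tau_X(U\cap X(\ad)^{\Br})$. Ono's formula \cite[Chapter IV]{Oes} states that $\tau(T)\,\#\Sh(T)=\beta(X)$. Hence the limit is $c_U$.

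Finally, let $d$ be a period of $a_n$. Comparing \eqref{eq:periodic} with the limit shows that the mean of $a_n$ over a period is $c_U(\log q)^\rho/(\rho-1)!$. This proves Theorem \ref{thm:main}, and with it Theorem \ref{thm:short}. \qed

\section{Wound groups}\label{sec:wound}

We prove Corollary \ref{cor:wound}. As $\Gt$ is solvable, $L=1$. The split group $R$ maps trivially to the wound group $G$, so $R\subset T$ and $R=1$. Theorem \ref{thm:structure} gives $\Gt\cong M$. Since $G$ is unipotent, $T$ is the maximal torus $\prod\Res_{F^{\rm s}_\alpha/F}\Gm$ of $M$. This gives the description of $G$.

Let $X'=\prod_\alpha\Res_{F_\alpha^{\rm s}/F}\mathbb P(F_\alpha)$, where $F_\alpha$ is viewed as a vector space over $F_\alpha^{\rm s}$. The map $f$ induces an equivariant birational map $X\dashrightarrow X'$ which is the identity on $G$. We check over $k=F_s$ that it is an isomorphism, using the notation of \S\ref{sec:structure}.

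The groups $G(F_v)$ are compact, so the boundary of $X$ has no smooth point; see \cite[\S2.3]{Alf}. Hence $k_i\neq k$ for all $i$. Write $k_i=k(a)$ and $\epsilon=a\otimes1-1\otimes a$, so that $k_i\otimes_k\bar F=\bar F[\epsilon]/(\epsilon^{[k_i:k]})$. In these coordinates the $i$-th component of $f$ is $f_i+\epsilon\,\partial f_i+\cdots$, where $\partial a=1$.

By Lemma \ref{lem:derivative}, at a general point of $\pi^{-1}(E_i)$ this component is $\epsilon$ times a unit, while the other components are units. Such tuples form a single $M$-orbit of codimension one. By equivariance, $E_i$ dominates the $i$-th boundary divisor of $X'_{\bar F}$. Thus $X\dashrightarrow X'$ is an isomorphism in codimension one.

An ample divisor on $X$ therefore corresponds to a big divisor on $X'$ with the same section ring. On a product of projective spaces every big divisor is ample. Hence $X\cong X'$. \qed

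\end{document}
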